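\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}

\begin{document}
\title{\large\bf Global Well-posedness for the 3D Zakharov-Kuznetsov Equation\\ in the Full Subcritical Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Zakharov-Kuznetsov equation on $\R^3$ is globally well-posed in $H^s$ for every $s>-\frac12$, for real data of any size and without symmetry. This is the whole range above the scaling exponent. The $H^s$ norm grows at most polynomially. We use no correction terms. We show instead that the high frequencies remain almost linear for arbitrarily long times, although the low frequencies are large and need not disperse. The proof combines the slow propagation of the low frequency mass with the fact that the nonlinearity is the derivative of an integrable function.
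\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the Zakharov-Kuznetsov equation (ZK)
\begin{equation}\label{ZK}
\left\{\begin{aligned}
&\partial_tu+\partial_x\Delta u+\partial_x(u^2)=0,\qquad z=(x,y)\in\R\times\R^2,\ t\in\R,\\
&u(0)=u_0\in H^s(\R^3),
\end{aligned}\right.
\end{equation}
with $u$ real. It models ion-acoustic waves in a magnetized plasma \cite{ZK}, and it was derived rigorously from the Euler-Poisson system in \cite{LLS}. The mass and the energy,
\[
\int u^2\,dz\qquad\text{and}\qquad\int\Big(\frac12|\nabla u|^2-\frac13u^3\Big)dz,
\]
are conserved, but no conserved quantity is known that controls a Sobolev norm of negative index. The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda z)$ preserves the norm of $\dot H^{-1/2}(\R^3)$.

On $\R^2$, following \cite{Fa,GH,MP}, Kinoshita \cite{Ki} proved local well-posedness for $s>-\frac14$. Shan, Wang and Zhang \cite{SWZ} showed that these solutions are global for $s>-\frac1{13}$. On $\R^3$, local well-posedness was proved for $s>\frac98$ by Linares and Saut \cite{LS} and for $s>1$ by Ribaud and Vento \cite{RV}. Molinet and Pilod \cite{MP} proved global well-posedness for $s>1$. Herr and Kinoshita \cite{HK} then obtained local well-posedness for all $s>-\frac12$, and hence global well-posedness in $L^2$. We know of no published global result below $L^2(\R^3)$.

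The question behind \cite{SWZ} is whether the rough local solutions are all global. The usual tools are Bourgain's frequency splitting \cite{Bo} and the $I$-method with correction terms \cite{CKSTT}. For \eqref{ZK}, the $I$-method with threshold $N$ has to be iterated about $N^{6|s|/(1-2|s|)}$ times. To approach $s=-\frac12$ one would therefore need increments smaller than every power of $N$, while three-wave resonances already obstruct the first correction term. We answer the question in three dimensions by a different method. Let $U(t)=e^{-t\partial_x\Delta}$.

\begin{theorem}\label{main}
Let $-\frac12<s<0$ and $\theta=\frac1{100}(s+\frac12)$. Then \eqref{ZK} is globally well-posed in $H^s(\R^3)$. There is $C=C(s)$ such that, for all $t\in\R$,
\begin{equation}\label{growth}
\|u(t)\|_{H^s}+\|u(t)-U(t)u_0\|_{H^{s+\theta/2}}\le\big(2+|t|+\|u_0\|_{H^s}\big)^C.
\end{equation}
\end{theorem}

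\begin{remark}
That is, the local solutions of \cite{HK} extend to every interval $[-T,T]$. They are unique in the Bourgain class used there and depend continuously on the data in $C([-T,T];H^s)$. The critical case $s=-\frac12$ is not treated here.
\end{remark}

We split the solution into a radiation part, which belongs to a Bourgain space on the whole time interval, and a low frequency \emph{core}, which may contain solitons. The main point is that the core is a small potential for the high frequencies, however long it acts. The bound on its mass does not give this, and we use two further facts.

First, the mass of the core moves slowly. We bound its flux through all Lipschitz hypersurfaces of small slope. Dilworth's theorem then dominates the mass density by a superposition of slow curves. This allows us to treat transversal resonances by the multilinear Kakeya inequality \cite{BCT}, in Guth's form for Lipschitz curves \cite{Gu}. Near the plane $\xi=0$ the core is no longer slow in $y$ compared with the radiation, and there we use a $TT^*$ argument based on curvature. Second, the core is generated from zero data by a source $\partial_xF$ with $F$ bounded in $L^1$. Duhamel's formula then leads to a fixed time operator of Radon transform type. Each of these arguments degenerates somewhere. The identity \eqref{det} shows that the last one applies where the others do not. Finally, an induction on the length of the time interval constructs the splitting.

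Several ideas are borrowed. The induction is modelled on Dodson's long-time Strichartz estimates \cite{Do}. The use of local energy and bilinear bounds over long times goes back to \cite{KT,IT}, among others; see also \cite{SZ} for the cubic Schr\"odinger equation on $\R^3$ in its full subcritical range. The link between Dilworth's theorem and timelike flows appears in \cite{HH}. Section \ref{quad} is a one-sided relative of the bilinear restriction arguments of Wolff and Tao \cite{Wo,Ta}, with the curvature condition of \cite{Le}. Lemma \ref{oneD} imitates the submultiplicativity argument for fractal uncertainty principles \cite{DJ}.

\medskip\noindent\textbf{Organization of the paper.} Section 2 contains the function spaces and the tools. Section 3 deduces Theorem \ref{main} from a trilinear estimate for cores. Sections 4 and 5 prove two pieces of that estimate, and Section 6 completes its proof.

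\medskip
We write $\zeta=(\xi,\eta)$ for the variable dual to $z$, $D=-i\nabla$, $\omega(\zeta)=\xi|\zeta|^2$ and $\LL=\partial_t+\partial_x\Delta$. Thus $U(t)=e^{it\omega(D)}$. A function has \emph{frequency at most $K$} if its spatial Fourier transform is supported in $|\zeta|\le K$. Fix an even $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For dyadic $\lambda\ge1$ put $u_{\le\lambda}=P_{\le\lambda}u=\chi(|D|/\lambda)u$. The dyadic pieces are $u_\lambda=u_{\le\lambda}-u_{\le\lambda/2}$, the lowest one being $u_{\le1}$.

We fix a small $\e>0$, to be chosen in terms of $s$, and set $b=\frac12+\e$. Implicit constants in norm estimates may depend on $s$ and $\e$. Those describing the size of frequencies, velocities and phases are absolute unless stated otherwise. We write $X\lessapprox Y$ for $X\lesssim\lambda^{C\e}Y$, where $C$ is absolute and $\lambda$ is the largest frequency involved. \emph{Negligible} means $O_n(\lambda^{-n})$ for all $n$.

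\section{Function spaces and some estimates}

\subsection{Bourgain spaces}
Put $\tilde u(\sigma)=\int e^{-it\sigma}U(-t)u(t)\,dt$ and $\|u\|_{X^{s,\beta}}=\|\langle\sigma\rangle^\beta\tilde u\|_{L^2_\sigma H^s}$. We call $\sigma$ the modulation. Then
\begin{equation}\label{transfer}
u(t)=\frac1{2\pi}\int e^{it\sigma}U(t)\tilde u(\sigma)\,d\sigma,\qquad\int\|\tilde u(\sigma)\|_2\,d\sigma\lesssim\|u\|_{X^{0,b}}.
\end{equation}
For $I=[t_0,t_1]\subset[0,1]$ let
\[
\|u\|_{X(I)}=\|u\|_{L^\infty(I;L^2)}+\|1_I\LL u\|_{X^{0,b-1}}.
\]
This norm is subadditive in $I$. By the standard linear estimates \cite{GTV}, $u$ has an extension with the same frequency support and with $X^{0,b}$ norm $\lesssim\|u(t_0)\|_2+\|1_I\LL u\|_{X^{0,b-1}}$. Multiplication by the indicator of a time interval is uniformly bounded on $X^{0,\pm(1-b)}$.

\begin{theorem}[{\cite[Theorem 3.1]{HK}}]\label{HKthm}
For each $s_*>-\frac12$ there are $b_*\in(\frac12,1)$ and $b'\in(b_*-1,0)$ such that $\|\partial_x(uv)\|_{X^{s_*,b'}}\lesssim\|u\|_{X^{s_*,b_*}}\|v\|_{X^{s_*,b_*}}$.
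\end{theorem}

By contraction this gives local well-posedness in $H^{s_*}$, with Lipschitz dependence and a time of existence depending only on the norm of the data.

\begin{lemma}\label{tri}
Let $I\subset[0,1]$ and let $u_j$ be supported at frequencies $\langle\zeta\rangle\sim N_j$. Then
\[
\Big|\int_I\!\int u_1u_2\,\partial_xu_3\Big|\lessapprox B\,\|u_1\|_{X^{0,b}}\|u_2\|_{X^{0,b}}\|u_3\|_{X^{0,1-b}}
\]
with $B=(N_3/N_1N_2)^{1/2}$. If $N_1\ll N_2$, one may also take $B=N_1^2N_2^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\lambda=\max N_j$. The part of $u_3$ with $|\sigma|\le\lambda^{20}$ has $X^{0,b}$ norm $\lessapprox\|u_3\|_{X^{0,1-b}}$. The rest has $L^2$ norm $\lesssim\lambda^{-9}\|u_3\|_{X^{0,1-b}}$ and is handled by the H\"older and Bernstein inequalities. So it suffices to prove the bounds with $\|u_3\|_{X^{0,b}}$ on the right, and with either $I$ or $\R$ as the time interval.

Apply Theorem \ref{HKthm} with $s_*=-\frac12+\e$. Test it on $u=v=\check\chi(t)U(t)f$, where $\hat f$ is an $L^2$-normalized bump of width $N/100$ at $(N,0,0)$. The function $\partial_x(uv)$ has modulation $\sim N^3$ and $L^2$ norm $\gtrsim N$. Hence $1+s_*+3b'\le2s_*$, which forces $b_*<1+b'<b$. Since also $-b'<b$, the first bound follows.

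For the second bound we may assume $N_1\le\lambda^{1/10}$. We estimate integrals of absolute values, so by \eqref{transfer} we may take the $u_j$ to be free waves with unit data. Cut $u_2,u_3$ into cubes of side $c\lambda$, and rotate in $y$ so that $|\eta_2|\ll\lambda$ on each interacting pair. Replace $\xi$ by the variable $E=\omega(\zeta)$, noting that $\partial_\xi\omega\sim\lambda^2$. Plancherel's theorem gives $\|u_2\|_{L^\infty_xL^2_{t,y}}\lesssim\lambda^{-1}$. Sobolev embedding on $[0,1]\times\R^3$ gives
\[
\|u_1\|_{L^2_xL^\infty_{t,y}}\lesssim N_1^{5/2},\qquad\|u_1\|_{L^2_{x,y_2}L^\infty_{t,y_1}}\lesssim N_1^2.
\]
So the part of $u_3$ with $|\xi|\lesssim N_1$ contributes $N_1^{7/2}\lambda^{-1}$.

In the remaining terms $u_2$ and $u_3$ both have $|\xi|\sim\Xi$ for a dyadic $\Xi\lesssim\lambda$. There $|\partial_{\eta_2}^2\xi(E,\eta)|\sim\Xi\lambda^{-2}$. Use Plancherel's theorem in $(t,y_1)$ and the one-dimensional Strichartz estimate with $x$ as time. For $j=2,3$ this gives $\|u_j\|_{L^6_{x,y_2}L^2_{t,y_1}}\lesssim\lambda^{-2/3}\Xi^{-1/6}$. Interpolating with $L^2([0,1]\times\R^3)$, we get $\|u_j\|_{L^4_{x,y_2}L^2_{t,y_1}}\lesssim\lambda^{-1/2}\Xi^{-1/8}$. These terms therefore contribute $\sum_\Xi N_1^2\Xi^{3/4}\lambda^{-1}\lesssim N_1^2\lambda^{-1/4}$.
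\end{proof}

\subsection{Densities, flux and cores}
Fix an even function $\phi\sim\langle z\rangle^{-10}$ of frequency at most $1$, with $\int\phi=1$ and $|\partial^\alpha\phi|\lesssim\phi$. One obtains it by convolving $\langle z\rangle^{-10}$ with a nonnegative band-limited Schwartz function. Put $\phi_K=K^3\phi(K\cdot)$. If $g$ has frequency at most $L$ and $L\ge K$, the reproducing formula gives, with absolute constants,
\begin{equation}\label{bern}
|g|\lesssim(L/K)^3\,|g|*\phi_K,\qquad|\partial^\alpha g|^2*\phi_K\lesssim L^{2|\alpha|}\,|g|^2*\phi_K.
\end{equation}

A function $\rho(t,z)\ge0$ is a \emph{density} of mass $M$ with velocities in $\mathcal V\subset\R^3$ if
\[
\rho(t,z)\,dz=\int\delta_{\Gamma(t)}\,d\nu(\Gamma)\quad\text{for all }t,
\]
where $\nu$ is a measure of total mass $M$ on Lipschitz curves with $\dot\Gamma\in\mathcal V$. Sums of densities are densities, and so are their convolutions in $z$ with finite positive measures.

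\begin{lemma}\label{free}
Let $\omega^*$ be a real polynomial of degree at most three with bounded coefficients. Let $\hat f$ be supported in $B(\zeta_0,r)$ with $|\zeta_0|+r\lesssim1$. Then $|e^{it\omega^*(D)}f|^2\lesssim\rho$ for a density $\rho$ of mass $\|f\|_2^2$ with velocities $-\nabla\omega^*(\zeta_0)+O(r)$.
\end{lemma}

\begin{proof}
By a Galilean transformation assume that $\zeta_0=0$ and that $\omega^*$ has no affine part. The wave $u$ satisfies $\partial_t|u|^2+\operatorname{div}j=0$, where $j$ is a combination of terms $\partial^\alpha u\,\partial^\beta\bar u$ with $1\le|\alpha|+|\beta|\le2$. Let $\rho=|u|^2*\phi_r$. By \eqref{bern}, $|u|^2\lesssim\rho$, and the smooth vector field $(j*\phi_r)/\rho$ is $O(r)$. Its flow transports $\rho$.
\end{proof}

For a continuous function $g$ on $I\times\R^3$ define the flux norm
\[
\|g\|_{\Sigma(\Lambda)}=\sup\Big\{\int|g(T(z),z)|\,dz\ :\ T:\R^3\to I,\ \operatorname{Lip}T\le\Lambda^{-1}\Big\}.
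\]
It dominates the $L^\infty_tL^1_z$ norm and is invariant under spatial translations. It is nonincreasing in $\Lambda$ and subadditive in $I$.

\begin{lemma}\label{dil}
If $g$ has frequency at most $K$, then $|g|\lesssim\rho$ on $I$, where $\rho$ is a density of mass at most $8\|g\|_{\Sigma(\Lambda)}$ and speed at most $2\Lambda$.
\end{lemma}

\begin{proof}
Tile $\R^3$ by cubes $Q$ of side $1/K$ and centre $z_Q$, and consider one of the eight parity classes. Within it, $\operatorname{dist}(Q,Q')\ge\frac12|z_Q-z_{Q'}|$. Order the pairs $(t,Q)$ by
\[
(t,Q)\preceq(t',Q')\iff|z_Q-z_{Q'}|\le2\Lambda(t'-t),
\]
and give $(t,Q)$ the weight $\int_Q|g(t,z)|\,dz$. For an antichain, the function equal to $t$ on $Q$ is $\Lambda^{-1}$-Lipschitz, and so extends to an admissible $T$. Thus every antichain has weight at most $\|g\|_{\Sigma(\Lambda)}$.

Take a finite set of pairs. By Dilworth's theorem \cite{Di} there is a measure on chains, of mass at most $\|g\|_{\Sigma(\Lambda)}$, which covers each pair with at least its weight. (For integer weights, replace each pair by that many incomparable copies; then scale and approximate.) Each chain lies on a curve of speed at most $2\Lambda$ through its points $(t,z_Q)$. Exhaust the pairs with rational $t$ and take a vague limit $\nu$. The set $\{\Gamma:\Gamma(t)=z_Q\}$ is compact, so its $\nu$-measure is at least $\int_Q|g(t)|$. Sum over the eight classes. By \eqref{bern}, $|g(t,z)|\lesssim\int\phi_K(z-\Gamma(t))\,d\nu$ for rational $t$, and then for all $t\in I$.
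\end{proof}

A \emph{$(K,\Lambda)$-weight} on $I$ is a function
\[
\psi(t,z)=\int\phi_K(z-z')\,\psi_0(t-T(z'))\,dz'.
\]
Here $\operatorname{Lip}T\le\Lambda^{-1}$, the smooth function $\psi_0$ decreases from $1$ to $0$, and $T(\R^3)+\operatorname{supp}\psi_0'\subset I$. So $\psi=1$ for $t\le t_0$, $\psi=0$ for $t\ge t_1$, and $\psi$ has frequency at most $K$. Moreover
\begin{equation}\label{weight}
|\partial_z^\alpha\psi|\lesssim K^{|\alpha|-1}\Lambda^{-1}|\psi_t|\quad(|\alpha|\ge1),\qquad\iint|\psi_t||g|\le\|g\|_{\Sigma(\Lambda)}.
\end{equation}
Conversely, let $\psi_0$ tend to a step function. If $g$ has frequency at most $L\ge K$, then \eqref{bern} and Fatou's lemma give
\begin{equation}\label{conv}
\|g\|_{\Sigma(\Lambda)}\lesssim(L/K)^3\sup_\psi\iint|\psi_t||g|.
\end{equation}

\begin{lemma}\label{flux}
There is an absolute $C_0\ge1$ with the following property. Let $f\in C^1(I;L^2)$ have frequency at most $L$. Let $\psi$ be a $(K,\Lambda)$-weight with $K\le L$ and $\Lambda\ge C_0L^2$.
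\begin{itemize}
\item[\rm(i)] $\frac12\iint|\psi_t||f|^2\le\|f(t_0)\|_2^2+2\big|\int_I\!\int\psi\bar f\,\LL f\big|$.
\item[\rm(ii)] $\|f^2\|_{\Sigma(C_0L^2)}\lesssim\|f\|_{X(I)}^2$.
\item[\rm(iii)] Suppose $f(t_0)=0$, $|\LL f|\le|\psi_t|g$ and $\iint|\psi_t|g^2\le M^2$. Then $\|f^2\|_{\Sigma(C_0L^2)}\lesssim M^2$ and $\|\widetilde{1_If}(\sigma)\|_2\lesssim M\langle\sigma\rangle^{-1}$.
\item[\rm(iv)] If $\Lambda\ge4C_0L^2$, then $\|1_I\psi f\|_{X^{0,1-b}}\lesssim\|f\|_{X(I)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\partial_t|f|^2+\operatorname{div}j=2\operatorname{Re}\bar f\LL f$, where $j$ is quadratic in $f$ and contains two derivatives. Integrate against $\psi$. By \eqref{bern} and \eqref{weight}, $\iint|\nabla\psi||j|\le CL^2\Lambda^{-1}\iint|\psi_t||f|^2$, which is absorbed if $C_0$ is large.

(ii) For free waves this follows from (i) and \eqref{conv}, using $(L,C_0L^2)$-weights. Then apply \eqref{transfer}.

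(iii) In the same way,
\[
\|f^2\|_{\Sigma(C_0L^2)}\lesssim\iint|\psi_t|g|f|\le M\|f^2\|_{\Sigma(C_0L^2)}^{1/2}.
\]
The norm is finite because $f\in C^1(I;L^2)$, so the first claim follows. In particular $\|f(t)\|_2\lesssim M$. By duality and (ii), $\|\int_Ie^{-it\sigma}U(-t)\LL f\,dt\|_2\lesssim M$. An integration by parts in $t$ gives the second claim.

(iv) By \eqref{weight},
\begin{equation}\label{comm}
|[\LL,\psi]f|\lesssim|\psi_t|\sum_{|\alpha|\le2}L^{-|\alpha|}|\partial^\alpha f|.
\end{equation}
If $f$ is a free wave, (iii) therefore applies to $(1-\psi)f$, and $\|\widetilde{1_I\psi f}(\sigma)\|_2\lesssim\langle\sigma\rangle^{-1}\|f(0)\|_2$. For general $f$ use \eqref{transfer}, and note that the kernel
\[
\langle\sigma\rangle^{1-b}\langle\sigma-\sigma'\rangle^{-1}\langle\sigma'\rangle^{-b}\lesssim\langle\sigma-\sigma'\rangle^{-1-2\e}+\langle\sigma\rangle^{-b}\langle\sigma'\rangle^{-b}
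\]
defines a bounded operator on $L^2(\R)$.
\end{proof}

\begin{definition}
A $K$-core of size $M$ on $I=[t_0,t_1]$ is a function $v(t)=\int_0^tU(t-t')\partial_xF(t')\,dt'$, where $F$ has frequency at most $K$, $F\in C(I;L^1)$, and
\[
\|v^2\|_{\Sigma(K^2)}\le M^2,\qquad\|F\|_{\Sigma(K^2)}+\|F\|_{L^\infty([0,t_0];L^1)}\le K^{1/2}M.
\]
The flux norms are taken on $I$ only.
\end{definition}

\begin{lemma}\label{cut}
Let $v$ be a $K$-core of size $M$ and $\psi$ a $(K,\Lambda)$-weight with $\Lambda\ge4C_0K^2$. Then $\psi v=v'-f$ on $I$, where $v'$ is a $2C_0^{1/2}K$-core of size $\lesssim M$, $f$ has frequency at most $2K$, and $\|1_If\|_{X^{0,1-b}}\lesssim M$.
\end{lemma}

\begin{proof}
Let $v'$ be generated by $\psi F$, and put $f=v'-\psi v$. Then $f(t_0)=0$ and $\LL f=\psi_xF-[\LL,\psi]v$. By Bernstein's inequality, $\|F^2\|_{\Sigma(K^2)}\lesssim K^4M^2$. In view of \eqref{weight} and \eqref{comm}, Lemma \ref{flux}(iii) applies to $f$ with $L=2K$. It gives the bound for $f$, and also the flux bound for $v'=\psi v+f$.
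\end{proof}

\subsection{Three tools from harmonic analysis}

\begin{lemma}[{\cite[Theorem 7]{Gu}}]\label{guth}
There is $\delta_0=\delta_0(\e)>0$ such that the following holds. For $j=1,2,3$ let $\nu_j$ be a finite measure on curves in $\R^3$ which are graphs over the $j$-th axis with Lipschitz constant at most $\delta_0$. Let $T_\Gamma$ be the indicator of the unit neighbourhood of $\Gamma$. Then, for every cube $Q$ of side $S\ge1$,
\[
\int_Q\prod_{j=1}^3\Big(\int T_\Gamma\,d\nu_j\Big)^{1/2}\lesssim S^\e\prod_{j=1}^3|\nu_j|^{1/2}.
\]
\end{lemma}

This is stated in \cite{Gu} for counting measures. The general case follows by approximation. The next lemma is a form of the theorem of Asada and Fujiwara \cite{AF}.

\begin{lemma}\label{AFlem}
Let $P(X,Y)$ be a real polynomial of bounded degree on $\R^n\times\R^n$. Let $Q_1,Q_2$ be boxes with all sides $\gtrsim\delta$, and let $\mathcal M$ be a matrix with $\|\mathcal M\|+\|\mathcal M^{-1}\|\lesssim1$. Suppose that $\|\nabla_X\nabla_YP-\mathcal M\|\le\frac12\|\mathcal M^{-1}\|^{-1}$ on $3Q_1\times3Q_2$. Then the operator $L^2(Q_2)\to L^2(Q_1)$ with kernel $e^{iP}$ has norm $O_\delta(1)$.
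\end{lemma}

\begin{proof}
By Markov's inequality, all derivatives of $\nabla_X\nabla_YP$ are $O_\delta(1)$ on $3Q_1\times3Q_2$. Hence $Y\mapsto P(X,Y)-P(X',Y)$ has gradient of size $\sim|X-X'|$ and higher derivatives $O_\delta(|X-X'|)$. The same holds with $X$ and $Y$ exchanged. Partition smoothly into cubes of side $c\delta$, integrate by parts and apply the Cotlar-Stein lemma.
\end{proof}

\begin{lemma}\label{oneD}
There is $\delta_0=\delta_0(\e)>0$ such that the following holds. Let $J,J'$ be intervals and $c\ne0$. Let $\Psi\in C^2(J\times J')$ be real, with $|c^{-1}\partial_t\partial_{t'}\Psi-1|\le\delta_0$. Then the operator $L^2(J')\to L^2(J)$ with kernel $e^{i\Psi}$ has norm $\lesssim|c|^{-1/2}(1+|c||J||J'|)^\e$.
\end{lemma}

\begin{proof}
Rescale and discard functions of one variable. We may then assume $J=[0,1]$, $J'=[0,L]$ and $\Psi=\int_0^t\!\int_0^{t'}g$, where $g$ is measurable and $|g-1|\le\delta_0$ on $\R^2$. Let $B(L)$ be the supremum, over such $g$, of the norm of
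\[
Tf(t)=e^{-|t|}\int_0^Le^{i\Psi(t,t')}f(t')\,dt'
\]
as a map into $L^2(\R)$. Clearly $B(1)\lesssim1$. It suffices to prove $B(L/\delta_0)\le CB(L)$ for $L\ge1$ with $C$ absolute, and then to take $\delta_0\le C^{-1/\e}$.

Split $f\in L^2[0,L/\delta_0]$ into pieces $f_n$ supported in $[nL,(n+1)L]$. For $t'$ in this interval,
\[
\partial_t\Psi(t,t')-nL=\big(\partial_t\Psi(t,nL)-nL\big)+\int_{nL}^{(n+1)L}g(t,r)1_{r<t'}\,dr,
\]
and the bracket is at most $L$ in size. So $\|(\partial_t-inL)Tf_n\|_2\le3LB(L)\|f_n\|_2$. Equivalently, $\|\langle\sigma/L-n\rangle\widehat{Tf_n}(\sigma)\|_2\le CB(L)\|f_n\|_2$. Since $\sum_n\langle\sigma/L-n\rangle^{-2}\le C$, the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\section{Almost conservation law}

The following estimate is proved in Sections 4--6.

\begin{proposition}[Trilinear estimate]\label{key}
There is $A=A(\e)$ such that the following holds. Let $v$ be a $K$-core of size $M$ on $I\subset[0,1]$, with $K\ge1$. Let $u_1,u_2$ be supported at frequencies $|\zeta|\sim\lambda\ge AK$, with $\|u_1\|_{X^{0,b}}=\|u_2\|_{X^{0,1-b}}=1$. Then
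\[
\Big|\int_I\!\int v\,u_1\,\partial_x\bar u_2\Big|\lessapprox M\lambda^{-1/2},\qquad
\Big|\int_I\!\int\partial_xv\,u_1\bar u_2\Big|\lessapprox MK^{1/2}\lambda^{-1}.
\]
\end{proposition}

Put $\kappa=\frac12-|s|=100\theta$, and fix $\e$ to be a sufficiently small multiple of $\theta$.

\begin{theorem}\label{acl}
Let $N\ge N_0(s)$ be dyadic. Let $u\in C([0,1];H^\infty)$ be a real solution of \eqref{ZK} with $\|u_0\|_{H^s}\le N^\e$. Then, for all $t\in[0,1]$ and $\lambda>N$,
\begin{equation}\label{goal}
\Big|\|u_{\le N}(t)\|_2^2-\|u_{\le N}(0)\|_2^2\Big|\le N^{2|s|},\qquad
\|1_{[0,t]}\partial_x(u^2)_\lambda\|_{X^{0,b-1}}\le\lambda^{|s|-\theta}.
\end{equation}
\end{theorem}

\begin{proof}
Since $u$ is smooth, there is a step $h>0$ such that \eqref{goal} for $t\le T$ implies \eqref{goal} with doubled right sides for $t\le T+h$. We may therefore assume the doubled bounds on an interval $[0,T]$, and prove \eqref{goal} there. They give
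\begin{equation}\label{boot}
\|u_{\le32N}\|_{L^\infty([0,T];L^2)}\lesssim N^{|s|+\e},\qquad\|u_\lambda\|_{X([0,T])}\lesssim N^\e\lambda^{|s|}\quad(\lambda>N).
\end{equation}
Call an interval $I\subset[0,T]$ \emph{good at level $K$} if, on $I$,
\[
\|u_\lambda\|_{X(I)}\le N^{2\e}\lambda^{|s|}\quad(\lambda>K),\qquad\|u_{\le K}^2\|_{\Sigma(16C_0K^2)}\le N^{2|s|+4\e}.
\]
Fix an integer $J\ge10/\theta$ and a dyadic constant $A_1\gg C_0A$, and set $K_j=A_1^{j-J}N$ for $0\le j\le J$. All these levels are comparable to $N$, with constants depending on $s$. We prove by induction that every interval of length at most $N^{j\theta-10}$ is good at level $K_j$.

Let $|I|\le N^{-10}$. By Bernstein's inequality, $1_I\partial_xP_{\le2N}(u_{\le32N}^2)$ has $L^2$ norm $\lesssim1$. The rest of $P_{\le2N}(u^2)$ consists of products of pieces with comparable frequencies above $N$. By Lemma \ref{tri} and \eqref{boot}, these contribute $\lessapprox N^{1/2-2\kappa}=N^{|s|-\kappa}$ in $X^{0,b-1}$. Hence $\|u_{\le2N}\|_{X(I)}\lesssim N^{|s|+\e}$. By Lemma \ref{flux}(ii), $I$ is good at level $K_0$.

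Now let $K=K_j$ and $K'=K_{j+1}$. Let $I=[t_0,t_1]$ be a union of $O(N^\theta)$ intervals that are good at level $K$.

\medskip\noindent\textbf{Step 1: core and radiation.} By subadditivity and Lemma \ref{flux}(ii), with $K_*=32C_0^{1/2}K$,
\[
\|u_\lambda\|_{X(I)}\lesssim N^{\theta+2\e}\lambda^{|s|}\quad(\lambda>K),\qquad\|u_{\le16K}^2\|_{\Sigma(K_*^2)}\lessapprox N^{2|s|+2\theta}.
\]
Let $F=-P_{\le K}(u_{\le16N}^2)$ for $t<t_0$ and $F=-P_{\le K}(u_{\le16K}^2)$ on $I$. Put $v=\int_0^tU(t-t')\partial_xF\,dt'$. Then
\[
u_{\le K}=v+U(t)P_{\le K}u_0+W.
\]
Here $W$ is the Duhamel integral of products of pieces with comparable frequencies, which exceed $N$ for $t<t_0$ and exceed $K$ on $I$. Lemma \ref{tri} gives $\|W_\mu\|_{X(I)}\lessapprox\mu^{1/2}N^{2\theta-2\kappa}\le\mu^{|s|}$ for $\mu\le2K$. Consequently $w=u-v$ satisfies
\begin{equation}\label{rad}
\|w_\mu\|_{X(I)}\lesssim N^{\theta+C\e}\mu^{|s|}\quad\text{for all }\mu\ge1.
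\end{equation}
By Lemma \ref{flux}(ii) and $|s|+\theta<\frac12$, $v$ is a $K_*$-core of size $\lessapprox N^{|s|+\theta}$.

\medskip\noindent\textbf{Step 2: high frequencies.} Put $L=2^{-10}K'$ and $V=u_{\le K'}=v+w_{\le K'}$. We claim that, for $\lambda\ge L/4$,
\begin{equation}\label{high}
\|1_I\partial_x(u^2)_\lambda\|_{X^{0,b-1}}+\|1_I\partial_x(V^2)_\lambda\|_{X^{0,b-1}}\lessapprox N^{2\theta}\lambda^{|s|-\kappa/10}.
\end{equation}
The two terms are treated alike. We have $(u^2)_\lambda=2(vw)_\lambda+(w^2)_\lambda$. By Proposition \ref{key} and duality, the first summand contributes $N^{|s|+2\theta}\lambda^{|s|-1/2}\lesssim N^{2\theta}\lambda^{|s|-\kappa}$. By Lemma \ref{tri} and \eqref{rad}, the second contributes
\[
N^{2\theta}\Big(\lambda^{1/2}\sum_{\mu\gtrsim\lambda}\mu^{-2\kappa+C\e}+\lambda^{|s|}\sum_{\mu\ll\lambda}\mu^{|s|}\min\{\mu^{-1/2},\mu^2\lambda^{-1/4}\}\Big).
\]
The last sum is largest at $\mu=\lambda^{1/10}$, and \eqref{high} follows. For large $N$ the left side of \eqref{high} is thus at most $\lambda^{|s|-\theta}$. With \eqref{boot}, this gives the first condition for $I$ to be good at level $K'$.

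\medskip\noindent\textbf{Step 3: flux.} Let $\psi$ be a $(K_*,16C_0K'^2)$-weight. Integrating over $I\times\R^3$,
\begin{align*}
-\iint\psi V\LL V={}&\iint\psi V\partial_x(V^2)+\iint\psi(V-u_{\le L})\,\partial_x\big(P_{\le K'}(u^2)-V^2\big)\\
&+\iint\psi u_{\le L}\,\partial_x(u^2-V^2)=:E_1+E_2+E_3.
\end{align*}
We have $E_1=-\frac23\iint\psi_xV^3$ and $\|V\|_\infty\lesssim N^{2-\kappa+\e}$. So $|E_1|\le\frac18\iint|\psi_t|V^2$ by \eqref{weight}.

The function $\psi(V-u_{\le L})$ has frequencies between $L/2$ and $3K'$. Lemma \ref{flux}(iv) and \eqref{high} give $|E_2|\lessapprox N^{2|s|+3\theta-\kappa/10}$.

In $E_3$ write $u^2-V^2=(u-V)(u+V)$. Only products of pieces of $w$ with comparable frequencies $\lambda\ge K'/4$ contribute. By Lemmas \ref{flux}(iv) and \ref{cut}, $\psi u_{\le L}=\psi v+\psi w_{\le L}$ is the sum of a core and a function in $X^{0,1-b}$, both of size $\lessapprox N^{|s|+\theta}$. The second bound of Proposition \ref{key} and Lemma \ref{tri} yield
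\[
|E_3|\lessapprox N^{|s|+3\theta+1/2}\sum_{\lambda\ge K'/4}\lambda^{-2\kappa+C\e}\lessapprox N^{2|s|+3\theta-\kappa}.
\]
Now Lemma \ref{flux}(i), \eqref{boot} and \eqref{conv} give $\|V^2\|_{\Sigma(16C_0K'^2)}\lesssim N^{2|s|+2\e}$. So $I$ is good at level $K'$, and the induction is complete.

In the last step of the induction $K'=N$, and we may take $I=[0,t]$ for any $t\le T$. Step 2 then gives the second bound in \eqref{goal}. The bounds for $E_2$ and $E_3$ also hold for $\psi\equiv1$, in which case $E_1=0$. This gives the first bound in \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Data in $H^\infty$ have global smooth solutions \cite{MP}. Apply Theorem \ref{acl} with $N\sim N_0+\|u_0\|_{H^s}^{1/\e}$. The first bound in \eqref{goal} controls $u_{\le N}$. The second gives $\|(u(t)-U(t)u_0)_\lambda\|_2\lesssim\lambda^{|s|-\theta}$ for $\lambda>N$. This proves \eqref{growth} for $0\le t\le1$. For $T\ge1$ apply it to $T^{2/3}u(Tt,T^{1/3}z)$; the rescaling changes Sobolev norms by at most a power of $T$. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$.

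Approximate a general $u_0\in H^s$ by smooth data. By \eqref{growth}, the corresponding solutions are bounded in $C([-T,T];H^s)$. The local theory of \cite{HK} therefore applies with a uniform time step. It shows that they converge to a solution on $[-T,T]$, and it gives uniqueness and continuous dependence. The bound \eqref{growth} passes to the limit.
\end{proof}

\section{The fixed time estimate}\label{fixed}

Section 6 reduces Proposition \ref{key} to the following rescaled setting, which is in force in this section and the next. We choose $\delta$ small in terms of $\e$, and then $A$ large in terms of $\delta$.

For $\lambda^{-10}\le a\lesssim1$ we now write
\[
\omega(\zeta)=a^2\xi^3+\xi|\eta|^2,\qquad U(t)=e^{it\omega(D)},\qquad\Omega=\{|\xi|\lesssim1,\ |(a\xi,\eta)|\sim1\}.
\]
On $\Omega$ we have $\partial_\xi\omega\sim1$. The Hessian $H(\zeta)$ of $\omega$ is linear in $\zeta$. We are given $I=[t_0,t_1]\subset[0,C\lambda^3]$ and $v=\int_0^tU(t-t')\partial_xF\,dt'$ with
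\begin{equation}\label{hyp}
\|F(t)\|_1\lesssim a\quad(t\le t_0),\qquad|v|^2+|F|\lesssim a\rho\quad\text{on }I.
\end{equation}
Here $\rho$ is a density of mass one with velocities $|\dot x|\le2A^{-2}$, $|\dot y|\le2A^{-2}a^{-1}$.

Let $\lambda^{-10}\le\mu\lesssim1$. Let $u_j=U(t)f_j$, $j=1,2$, where $\|f_j\|_2=1$ and $\hat f_j$ is supported in $\Omega\cap B(\zeta_0,C\mu)$ with $\zeta_0\in\Omega$. After splitting $\Omega$ into finitely many small balls, Lemma \ref{free} bounds $|u_j|^2$ by a density with $\dot x\le-c$. So, for any curve $\Gamma=(\Gamma_x,\Gamma_y)$ with $|\dot\Gamma_x|\le2A^{-2}$ and any $R>0$,
\begin{equation}\label{smooth}
\int\|u_j(t)\|_{L^2(|x-\Gamma_x(t)|\le R)}^2\,dt\lesssim R.
\end{equation}

A multiplier $m(k)$, $k=(k_x,k_y)$, is \emph{admissible} if it is supported where $|k|\sim\mu$ and $|(ak_x,k_y)|\ll1$, and if
\[
\|\check m\|_1\lesssim1,\qquad|\partial^\alpha m|\lesssim\mu^{-2|\alpha|},
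\]
with constants that may depend on $\delta$. Then $|m(D)v|^2\lesssim a\rho'$, where $\rho'$ has the same mass and velocities as $\rho$. Let $\varpi$ be supported in $I$, with $\|\varpi'\|_1\lesssim1$ and $|\varpi^{(n)}|\lesssim(\lambda^{-\e}\mu^2)^n$. For $|\sigma|\ll\mu^2$ put
\[
\BB(m)=\iint\varpi(t)e^{it\sigma}\,m(D)v\;u_1\bar u_2\,dz\,dt.
\]
Finally, we use the notation $k=\zeta_2-\zeta_1$ and
\begin{gather*}
\Phi=\omega(k)+\omega(\zeta_1)-\omega(\zeta_2),\qquad n_0=\nabla\omega(\zeta_0),\qquad H_0=H(\zeta_0),\qquad\Pi=n_0^\perp,\\
\Theta(k_0,\gamma)=\{rk_0+k':|r-1|\le\delta,\ |k'|\le\delta\gamma\mu\}.
\end{gather*}

\begin{proposition}\label{fix}
Let $m$ be admissible.
\begin{itemize}
\item[\rm(i)] If $|\Phi|\gtrsim\mu^2$ for $k\in\operatorname{supp}m$ and $\zeta_1,\zeta_2$ within $c\mu$ of $\Omega\cap B(\zeta_0,C\mu)$, then $|\BB(m)|\lessapprox a$.
\item[\rm(ii)] Suppose $\mu\le\delta^3a^2$ and $\operatorname{supp}m\subset\Theta(k_0,3a^2)$, where
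\[
k_0\in\Pi,\qquad|k_0|\sim\mu,\qquad|\omega(k_0)|\sim\mu^3,\qquad\big|\det H(k_0)|_\Pi\big|\sim a^2\mu^2.
\]
Then $|\BB(m)|\lessapprox1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\tau_1=\lambda^\e\mu^{-3}$. Write $1_{r\ge0}=\sum_\tau\chi_\tau(r)$ over $\tau=2^n\tau_1$, $n\ge0$, where $\chi_{\tau_1}=1_{r\ge0}\chi(r/\tau_1)$ and the other $\chi_\tau$ are bumps on $r\sim\tau$. Let $\vartheta$ be a cutoff, smooth at scale $c\mu$, which equals one on the supports of the $\hat f_j$. Inserting the formula for $v$ gives
\[
\BB(m)=c\sum_\tau\iint e^{it'\sigma}F(t',z)\,\mathcal A_{\tau,t'}\big(u_1(t',z+\cdot),u_2(t',z+\cdot)\big)\,dz\,dt'.
\]
Here $\mathcal A_{\tau,t'}$ is the sesquilinear form whose kernel on the Fourier side is
\begin{equation}\label{ker}
k_xm(k)\vartheta(\zeta_1)\vartheta(\zeta_2)\int e^{ir(\Phi+\sigma)}\varpi(t'+r)\chi_\tau(r)\,dr.
\end{equation}
Let $\alpha_\tau$ be the supremum over $t'$ of its norm on $L^2\times L^2$.

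Each derivative of \eqref{ker} costs a factor $O(\tau)$. Up to a negligible error we may therefore restrict both $u_j(t')$ to the ball of radius $\lambda^\e\tau$ about $z$. For $t'\in I$ we use \eqref{hyp} and \eqref{smooth}. Among the times $t'<t_0$, only an interval of length $O(\tau)$ contributes. Hence, up to a negligible error,
\begin{equation}\label{duh}
|\BB(m)|\lessapprox a\sum_\tau\tau\alpha_\tau,
\end{equation}
and there are $O(\log\lambda)$ nonzero terms.

For $\tau=\tau_1$ the kernel is $\lesssim\mu\min\{\tau_1,|\Phi+\sigma|^{-1}\}$. On its support $|\partial_{\xi_j}\Phi|\sim1$, because $\partial_\xi\omega(k)\ll1$. Schur's test gives $\alpha_{\tau_1}\lessapprox\mu^3$, so this term contributes $\lessapprox a$. In case (i) all the other kernels are negligible, by integration by parts in $r$. This proves (i).

For (ii) it remains to show that $\alpha_\tau\lessapprox(a\tau)^{-1}$ for $\tau>\tau_1$. Let $e_0=n_0/|n_0|$ and $e_1=k_0/|k_0|$, and let $e_2\in\Pi$ be a unit vector with $H(k_0)(e_1,e_2)=0$. Since $H(k_0)(k_0,k_0)=6\omega(k_0)$, this basis is uniformly nondegenerate, and
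\[
|H(k_0)(e_1,e_1)|\sim\mu,\qquad|H(k_0)(e_2,e_2)|\sim a^2\mu.
\]
By orthogonality we may restrict $\zeta_1$ and $\zeta_2$ to boxes whose centres differ by $k_0$. Their sides are $\sim\delta\mu$ along $e_1$ and $\sim\delta a^2\mu$ along $e_0,e_2$. We then remove the factor $k_xm(k)$, at the cost $O(\mu)$, by writing it as a Fourier integral.

Next we add one variable on each side, as is usual for Radon transforms \cite[Ch.~XI]{St}. After a partition of unity and a change of $\tau$ by a bounded factor, the integral in \eqref{ker} is $\tau\int g(r)e^{i\tau r(\Phi+\sigma)}dr$. Here $g$ is supported in $|r-1|\le\delta$, with $\|g'\|_1\lesssim1$ and $\|g''\|_1\lesssim\lambda^C$. Substitute $r=r_1r_2$ and average over $|r_1-1|\le\delta$. The Mellin transform of $g$ has $L^1$ norm $O(\log\lambda)$, and it separates $g(r_1r_2)$ into products $r_1^{i\nu}r_2^{i\nu}$. Thus $\alpha_\tau\lessapprox\mu\tau\|T\|$, where $T$ has kernel $e^{iP}$ on boxes in $\R^4$ with $r_j=1+O(\delta)$, and
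\[
P(r_1,\zeta_1;r_2,\zeta_2)=\tau r_1r_2(\Phi+\sigma).
\]
The mixed Hessian of $P/\tau$ is
\[
\begin{pmatrix}O(\mu)&-r_2n_0^T+O(\mu)\\ r_1n_0+O(\mu)&-r_1r_2H(k)\end{pmatrix},\qquad H(k)=(1+O(\delta))H(k_0)+O(\delta a^2\mu).
\]
Measure $r_j$ and the coordinates along $e_0,e_1,e_2$ in the units
\[
\tau^{-1/2},\qquad\tau^{-1/2},\qquad(\tau\mu)^{-1/2},\qquad(\tau a^2\mu)^{-1/2}.
\]
The mixed Hessian of $P$ is then within $O(\delta+\mu^{1/2}/a)=O(\delta)$ of a constant matrix. The only nonzero entries of that matrix are $(r,e_0)$, $(e_0,r)$, $(e_1,e_1)$ and $(e_2,e_2)$, and they have size $\sim1$.

If $\tau\ge(a^2\mu)^{-3}$, all the rescaled sides are $\gtrsim\delta$. Lemma \ref{AFlem} then bounds $\|T\|$ by the product of the four units, which is $(\tau^2a\mu)^{-1}$. If $\tau<(a^2\mu)^{-3}$, freeze the two $e_2$ coordinates and enlarge the $e_0$ sides to $\delta\mu$. Since $\tau\ge\mu^{-3}$, Lemma \ref{AFlem} applies in the three remaining variables. Integration in the frozen ones gives the factor $a^2\mu\le(\tau a^2\mu)^{-1/2}$, so the bound for $\|T\|$ is the same. In both cases $\alpha_\tau\lessapprox(a\tau)^{-1}$.
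\end{proof}

\section{Quadrilinear estimate}\label{quad}

The next bound uses only that the core is slow in the $x$ direction. By $TT^*$ it becomes an estimate for a quadrilinear form.

\begin{proposition}\label{wolff}
Suppose that $\mu\ll1$, $|\det H_0|\sim1$ and $|k_0|\sim\mu$, and that
\[
\mu^{-2}|H_0(k_0,k_0)|+\mu^{-3}|\omega(k_0)|\gtrsim1,\qquad\gamma\sim\mu^{-2}|H_0(k_0,k_0)|+\mu.
\]
If $m$ is admissible and supported in $\Theta(k_0,\gamma)$, then
\[
\int_I\!\int|m(D)v||u_1||u_2|\lessapprox a^{1/2}\gamma^{-1/4}
\]
whenever the $\hat f_j$ are supported in a pair of interacting translates of the ellipsoid defined below. In general, $|\BB(m)|\lessapprox a^{1/2}\gamma^{-1/4}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: rescaling.} Take an orthonormal basis with $e_1=k_0/|k_0|$ and $e_3\perp H_0e_1$. In it let $B=\operatorname{diag}(1,\gamma,\gamma^{1/2})$, and consider the ellipsoid $\mathcal E=\{\mu B\zeta^*:|\zeta^*|\le C\delta\}$. Then $\Theta(k_0,\gamma)\subset k_0+\mathcal E$. By orthogonality, after increasing $C$, it suffices to prove the first claim for $\hat f_j$ supported in $\zeta_j+\mathcal E$, where $\zeta_2-\zeta_1=k_0$ and $\zeta_j=\zeta_0+O(\mu)$.

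Put $n_j=\nabla\omega(\zeta_j)$, $d=n_2-n_1$ and $\mathcal W_j=H(\zeta_j)^{-1}(d,d)$. Since
\[
d=H(\zeta_1)k_0+\tfrac12H(k_0)k_0=H(\zeta_2)k_0-\tfrac12H(k_0)k_0,
\]
we find
\[
\mathcal W_j=H_0(k_0,k_0)+O(\mu^3),\qquad\mathcal W_1-\mathcal W_2=6\omega(k_0)+O(\mu^4).
\]
Use the first relation if $|H_0(k_0,k_0)|\gg\mu^3$, and the second otherwise. In both cases $\max_j|\mathcal W_j|\gtrsim\gamma\mu^2$. By symmetry we assume that this holds for $j=2$.

Set $\zeta=\zeta_2+\mu B\zeta^*$, $t^*=\gamma\mu^2t$ and $z^*=\mu B(z+tn_2)$. The symbol becomes a cubic polynomial $\omega^*$ with no affine part and with Hessian $H^*=\gamma^{-1}BH(\zeta_2)B$ at the origin. Its coefficients are bounded, because $H_0(e_1,e_1)=O(\gamma)$, $H_0(e_1,e_3)=0$ and $\mu\lesssim\gamma$. Also $|\det H^*|\sim1$. By Lemma \ref{free}, $|u_1|^2\lesssim\rho_1$ for a positive density of mass one, given by a measure $\nu_1$. In the starred variables its velocities are $d^*+O(\delta)$, where
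\[
d^*=(\gamma\mu)^{-1}Bd=O(1),\qquad|(H^*)^{-1}(d^*,d^*)|=|\mathcal W_2|/\gamma\mu^2\sim1.
\]
In the original variables they are $-n_2+O(\mu)$.

\medskip\noindent\textbf{Step 2: the kernel between two curves.} Let $\vartheta$ be a bump adapted to $\zeta_2+\mathcal E$ and equal to one there. Let $\mathcal K(t,z)$ be the kernel of $U(t)\vartheta(D)^2$. Up to a character, it equals $\mu^3\gamma^{3/2}\mathcal K^*(t^*,z^*)$, where $\mathcal K^*$ is the corresponding kernel for $\omega^*$.

Make a Whitney decomposition of $I\times I$ into squares $J\times J'$. Each square has side $\delta\tau$ and lies at distance $\sim\tau$ from the diagonal, for a dyadic $\tau\ge\tau_0=(\gamma\mu^2)^{-1}$. For $\tau=\tau_0$ we also allow smaller distances. We claim that, for any curves $\Gamma,\Gamma'$ of $\rho_1$,
\begin{equation}\label{curve}
\big\|\mathcal K(t-t',\Gamma(t)-\Gamma'(t'))\big\|_{L^2(J')\to L^2(J)}\lessapprox\mu^{-1}\gamma^{-1/2}\tau^{-1}.
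\end{equation}
In the starred variables this is the bound $1/\tau^*$ for $\mathcal K^*$, with $\tau^*=\tau/\tau_0$. It is trivial for $\tau=\tau_0$. For larger $\tau$, stationary phase gives
\[
\mathcal K^*(t,z)=|t|^{-3/2}e^{it\Psi(z/t)}g_\pm(z/t)+O_\delta(|t|^{-5/2}).
\]
The $g_\pm$ are smooth and supported in a ball of radius $O(\delta)$, and $\Psi''(0)=-(H^*)^{-1}$. The error term is acceptable. If the main term does not vanish on $J\times J'$, then $Z=(\Gamma(t)-\Gamma'(t'))/(t-t')$ is $O(\delta)$ on the whole square. We remove the amplitude by a Fourier expansion in $(t,z)/\tau^*$, which leaves the factor $(\tau^*)^{-3/2}$. By approximation we may take the curves smooth. The mixed derivative of the phase is
\[
-(t-t')^{-1}\,\Psi''(Z)\big(\dot\Gamma(t)-Z,\dot\Gamma'(t')-Z\big)=c\,(1+O(\delta)),\qquad|c|\sim1/\tau^*.
\]
Lemma \ref{oneD} now gives \eqref{curve}.

\medskip\noindent\textbf{Step 3: summation.} By duality and $TT^*$, it suffices to show that
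\[
\mathcal Q=\iint\!\!\iint\mathcal K(t-t',z-z')\,(\rho_1G)(t',z')\,\overline{(\rho_1G)(t,z)}
\]
is $\lessapprox\gamma^{-1/2}$ for every $G$ with $\rho_1|G|^2\le1_I\rho'$. Write both factors $\rho_1$ as integrals over curves, and fix $\tau$. Let $R=\lambda^\e\mu\tau$. The kernel $\mathcal K^*$ is negligible for $|z^*|\ge\lambda^\e\langle t^*\rangle$. So, for a square $J\times J'$, we need only keep the pairs of curves with $|\Gamma_x-\Gamma'_x|\le CR$ throughout $J\cup J'$. To these we apply \eqref{curve} and $2XY\le X^2+Y^2$. Each $J$ has boundedly many partners $J'$, so scale $\tau$ contributes
\[
\lessapprox\frac1{\mu\gamma^{1/2}\tau}\int d\nu_1(\Gamma')\iint_{|x-\Gamma'_x(t)|\le CR}\rho_1|G|^2\,dz\,dt.
\]
The curves of $\rho'$ are slow in $x$, whereas $\dot\Gamma'_x\le-c$. The inner integral is therefore $O(R)$. Summing over the $O(\log\lambda)$ scales gives $|\mathcal Q|\lessapprox\gamma^{-1/2}$.
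\end{proof}

\section{Trilinear estimate}

We now prove Proposition \ref{key}, with $M=1$. As in Lemma \ref{tri}, we may assume $\|u_2\|_{X^{0,b}}=1$. Decompose $u_1,u_2$ dyadically in $|\xi|$, and let $a\lambda$ be the larger of the two sizes. The part with $a\le\lambda^{-10}$ is handled by the H\"older and Bernstein inequalities. For each of the other $O(\log\lambda)$ values of $a$, pass to the variables
\[
(a\lambda^3t,\ a\lambda x,\ \lambda y).
\]
Rescale the $u_j$ so as to preserve their $L^2_z$ norms, and replace $v,F$ by $\lambda^{-3/2}v,\lambda^{-7/2}F$. Each of the two integrals in Proposition \ref{key} equals $\lambda^{-1/2}$ times its rescaled version. By Lemma \ref{dil}, \eqref{hyp} holds. The frequencies of the $u_j$ lie in $\Omega$, one of them with $|\xi|\sim1$, and those of $v$ satisfy $|(ak_x,k_y)|\le K/\lambda$.

Let $m_\mu(k)=\chi(|k|/\mu)-\chi(2|k|/\mu)$ for dyadic $\mu\lesssim1$. The frequencies $|k|\le\lambda^{-10}$ are again handled by Bernstein's inequality. For the others we prove, with $C_1$ a large absolute constant,
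\begin{equation}\label{dy}
\Big|\int_I\!\int m_\mu(D)v\;u_1\bar u_2\Big|\lessapprox
\begin{cases}a^{1/2},&\mu\ge C_1K/\lambda,\\ 1,&\mu<C_1K/\lambda.\end{cases}
\end{equation}
This implies the first estimate of Proposition \ref{key}, since $\partial_x$ is now bounded on $u_2$. For the second estimate, $\partial_x$ multiplies $m_\mu$ by $\mu$ times a symbol of the same type. Since $\mu\lesssim\min\{1,K/a\lambda\}$, we have $\mu a^{1/2}\lesssim(K/\lambda)^{1/2}$. So both lines of \eqref{dy} then give at most $(K/\lambda)^{1/2}$, as required.

By orthogonality we may assume in \eqref{dy} that both $u_j$ have frequencies in one ball $B(\zeta_0,C\mu)$.

\subsection{High modulation}
For a free wave with unit data and frequencies in $\Omega\cap B(\zeta_0,C\mu)$, \eqref{bern} and \eqref{smooth} give $\int|u(t,\Gamma(t))|^2dt\lesssim\mu^2$ along each curve of $\rho'$. Hence, by \eqref{transfer},
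\begin{equation}\label{bil}
\|m_\mu(D)v\;u_j\|_{L^2(I\times\R^3)}\lesssim a^{1/2}\mu.
\end{equation}
The quantity $\||\sigma|^{1/2}\tilde u_j\|_{L^2}$ is invariant under the rescaling. So the part of $u_j$ with modulation at least $c\mu^2$ has $L^2$ norm $\lesssim\mu^{-1}$. By \eqref{bil} it contributes $O(a^{1/2})$ to \eqref{dy}.

\subsection{Low modulation}
By \eqref{transfer} we may now take the $u_j$ to be free waves, at the price of a factor $e^{it\sigma}$ with $|\sigma|\ll\mu^2$. Replace $1_I$ by a cutoff $\varpi$ as in Section \ref{fixed} which differs from it on a set of measure $O(\lambda^\e\mu^{-2})$. By \eqref{bil}, the error is $\lessapprox a^{1/2}$. It remains to estimate $\BB(m_\mu)$.

\medskip\noindent\textbf{Case 1.} $\mu\ge C_1K/\lambda$.

We may multiply $m_\mu$ by $\chi(C_1|k_y|/\mu)\chi(C_1|(ak_x,k_y)|)$, which equals one on the frequency support of $v$. The result is admissible. On its support $|k_y|\ll|k_x|\sim\mu$ and $|\omega(k)|\ll\mu$. As $\partial_\xi\omega\sim1$ on the segment $[\zeta_1,\zeta_2]$, we get $|\Phi|\gtrsim\mu$. Proposition \ref{fix}(i) proves \eqref{dy}.

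\medskip
From now on $\mu<C_1K/\lambda\le C_1/A$, so that $\Phi=-k\cdot n_0+O(\mu^2)$. Proposition \ref{fix}(i) disposes of everything except
\[
m_{\rm res}(k)=m_\mu(k)\,\chi\big(k\cdot n_0/C_1\mu^2\big),
\]
which is supported within $O(\mu^2)$ of the plane $\Pi$. Rotate in $y$ so that $\zeta_0=(\xi_0,\eta_0,0)$. We have $|\xi_0|\sim1$ and $\eta_0^2+3a^2\xi_0^2\sim1$. Put
\[
\ell=\frac{\eta_0^2}{\eta_0^2+3a^2\xi_0^2},\qquad\beta=\frac{2\xi_0\eta_0}{\eta_0^2+3a^2\xi_0^2},\qquad h=4\ell^2-1.
\]
Then $1-\ell\sim a^2$, $\eta_0\beta=2\ell\xi_0$ and $3a^2\beta^2=4\ell(1-\ell)$. The points of $\Pi$ are $k=(-\beta p,p,q)$, and on $\Pi$
\begin{equation}\label{forms}
H_0(k,k)=2\xi_0(q^2-hp^2),\qquad\omega(k)=-\beta p\big((1+a^2\beta^2)p^2+q^2\big).
\end{equation}
Taking the Hessian of the second expression in $(p,q)$, we obtain
\begin{equation}\label{det}
\det H(k)|_\Pi=4\beta^2\Big[4(1-\ell)(1+2\ell)\,p^2-(q^2-hp^2)\Big].
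\end{equation}
Thus a point $k_0\in\Pi$ with $|k_0|\sim\mu$ satisfies the conditions of Proposition \ref{fix}(ii) whenever
\begin{equation}\label{ok}
|\beta|\sim1,\qquad|p|\sim\mu,\qquad|q^2-hp^2|\ll a^2\mu^2.
\end{equation}
Let $a_0$ be a small absolute constant.

\medskip\noindent\textbf{Case 2.} $\mu<C_1K/\lambda$ and $a<a_0$.

Here $|\eta_0|\sim|\beta|\sim1$, $h=3+O(a^2)$ and $|\det H_0|=8|\xi_0||3a^2\xi_0^2-\eta_0^2|\sim1$. Define
\[
\gamma(k)=\mu^{-2}|H_0(k,k)|+\mu+\delta^3a^2.
\]
By \eqref{forms}, on $\operatorname{supp}m_{\rm res}$ this is comparable to $\mu+\delta^3a^2$ plus the angle between $k$ and the nearer of the lines $q=\pm h^{1/2}p$. So the region $\gamma(k)\sim\gamma$ lies in boundedly many cylinders of length $O(\mu)$ and radius $O(\gamma\mu)$ around these lines. Take a partition of unity adapted to these cylinders and subdivide each one $O_\delta(1)$ times. This splits $m_{\rm res}$ into $O_\delta(\log\lambda)$ admissible pieces $m$. Each is supported in a tube $\Theta(k_0,\gamma)$ with $k_0\in\operatorname{supp}m_{\rm res}$ and $\gamma=\gamma(k_0)$.

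\smallskip\noindent\textbf{Case 2.1.} $\gamma\ge2\delta^3a^2$. The hypotheses of Proposition \ref{wolff} hold by \eqref{forms}. Hence $|\BB(m)|\lessapprox a^{1/2}\gamma^{-1/4}\lesssim1$.

\smallskip\noindent\textbf{Case 2.2.} $\gamma<2\delta^3a^2$. Then $\mu\le\delta^3a^2$. The projection $k_0'$ of $k_0$ onto $\Pi$ satisfies \eqref{ok}, and $\Theta(k_0,\gamma)\subset\Theta(k_0',3a^2)$. Proposition \ref{fix}(ii) gives $|\BB(m)|\lessapprox1$.

\medskip\noindent\textbf{Case 3.} $\mu<C_1K/\lambda$ and $a\ge a_0$.

Since $A$ is large, $\mu\le\delta^3a^2$ and the velocities of $\rho$ are at most $\delta$. Split $m_{\rm res}$ into $O_\delta(1)$ admissible pieces $m$, each supported in a tube $\Theta(k_0,a^2)$ with $k_0=(-\beta p,p,q)\in\Pi$. Fix an absolute constant $c_1\ll a_0^2$.

\smallskip\noindent\textbf{Case 3.1.} $|hp|+|q|\le c_1\mu$. Then $|p|\sim\mu$ and $|h|\ll1$. So $\ell$ is close to $\frac12$ and $|\beta|\sim1$. Thus \eqref{ok} holds, and Proposition \ref{fix}(ii) gives $|\BB(m)|\lessapprox1$.

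\smallskip\noindent\textbf{Case 3.2.} $|hp|+|q|>c_1\mu$. By orthogonality, assume that $\hat f_j$ is supported in $B(\zeta_j,C\delta\mu)$ with $\zeta_2-\zeta_1=k_0$. Put $n_j=\nabla\omega(\zeta_j)$, so that $n_2-n_1=H_0k_0+O(\mu^2)$. By \eqref{forms}, the component of $H_0k_0$ along $\Pi$ has size $\sim|hp|+|q|$. Hence
\begin{equation}\label{trans}
|n_1\wedge(n_2-n_1)|\sim\mu.
\end{equation}
Write $u_3=m(D)v$. By \eqref{bern}, \eqref{hyp} and Lemma \ref{free}, there are probability measures $\nu_j$ such that, on $I$,
\[
|u_j(t,z)|^2\lesssim\mu^3\int1_{|z-\Gamma(t)|\le1/\mu}\,d\nu_j(\Gamma).
\]
The velocities are $-n_j+O(\delta\mu)$ for $j=1,2$, and $O(\delta)$ for $j=3$.

Pass to the variables $\mu^2t$ and $\mu(z+tn_1)$. Integrate along the normal to the plane $E=\operatorname{span}\{n_1,n_2\}$, placing two factors in $L^2$ and one in $L^\infty$. With the curves projected onto $E$, we get
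\[
|\BB(m)|\lesssim\mu^{-1/2}\int_{\mu^2I\times E}\prod_{j=1}^3\Big(\int1_{|z-\Gamma(t)|\le1}\,d\nu_j\Big)^{1/2}.
\]
The graphs of the three families have directions within $O(\delta)$ of
\[
(1,0),\qquad\big(1,(n_1-n_2)/\mu\big),\qquad(0,n_1).
\]
By \eqref{trans}, these form a uniformly nondegenerate basis of $\R\times E$. Let $T_\Gamma$ be the indicator of the $\mu$-neighbourhood of the graph of $\Gamma$. Then
\[
1_{|z-\Gamma(t)|\le1}\lesssim\mu^{-d_j}\int_{z'\in E,\ |z'|\le C}T_{\Gamma+z'}(t,z)\,dz',\qquad d_1=d_2=2,\quad d_3=1.
\]
The better exponent $d_3$ holds because a curve of the third family travels a distance $\sim1$ in time $\mu$.

Apply Lemma \ref{guth} at scale $\mu$, after a linear change of variables, on cubes of side $\lambda^C$. Each curve meets boundedly many of these cubes, so the estimates can be summed. We obtain
\[
|\BB(m)|\lessapprox\mu^{-1/2}\mu^{-5/2}\mu^3=1.
\]
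This proves \eqref{dy} in all cases. Proposition \ref{key}, and with it Theorem \ref{main}, follows. \qed

\end{document}
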